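\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\db}{\bar\partial}
\newcommand{\ve}{{\varepsilon}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}

\numberwithin{equation}{section}

\begin{document}

\title[Analytic capacities and affine maps]{Analytic capacities of Orlicz spaces, affine maps and positive measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dowling and O'Farrell asked how the analytic capacity attached to a function space behaves under real affine maps. We show that its null sets need not be preserved. For every $q>0$ there is a Cantor set which is not removable for analytic functions in $\exp L^q$, although its image under any invertible affine map other than a similarity is removable. For finite Young functions $\Phi$ of lower type greater than two, affine invariance holds in $L^\Phi$ exactly when $\Phi$ is doubling at infinity. On the other hand, for every Banach function lattice on which the maximal operator is bounded, we prove that the analytic capacity is comparable to the one generated by positive measures, and that it is semiadditive.
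\end{abstract}

\maketitle

\section{Introduction}

This paper deals with removable singularities for classes of unbounded analytic functions on which the Beurling transform does not act, the exponential Orlicz classes being the main example. We show that the removable sets for these classes are not invariant under affine maps, which solves a problem of Dowling and O'Farrell. We also describe the removable sets in terms of positive measures.

We begin with the definitions. The Cauchy transform of a compactly supported complex measure $\sigma$ is
$$\CC\sigma(z)=\int\frac{d\sigma(y)}{z-y},$$
so that $\db\,\CC\sigma=\pi\sigma$. By a {\em function lattice} we mean a Banach space $X\neq\{0\}$ of Lebesgue measurable functions on $\C$ such that $|f|\leq|g|$ a.e.\ and $g\in X$ imply $f\in X$ and $\|f\|_X\leq\|g\|_X$. A compact set $E\subset\C$ is {\em removable for $X$} if, for every open set $U\supset E$, each function $f$ analytic in $U\setminus E$ with $f\chi_{U\setminus E}\in X$ extends analytically to $U$. The associated capacity is
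$$\gamma_X(E)=\sup|f'(\infty)|,$$
where $f$ ranges over the functions analytic in $\C\setminus E$ with $f(\infty)=0$ and $\|f\chi_{\C\setminus E}\|_X\leq1$. We also set
$$\gamma_{X,+}(E)=\sup\bigl\{\mu(E):\ \mu\geq0,\ \supp\mu\subset E,\ \|\CC\mu\|_X\leq1\bigr\}.$$
For $X=L^\infty$ these are the analytic capacity $\gamma$ and the capacity $\gamma_+$.

A real affine map does not preserve analyticity, and so it is not clear that it should preserve removability. Nevertheless, it does so for the classical spaces. For $L^p$, $2<p<\infty$, the removable sets are the null sets of a Sobolev capacity (see \cite{Hedberg}, and \cite{Bjorn} for weighted versions), and for $BMO$ they are the sets of zero length \cite{Kaufman}. Dowling and O'Farrell \cite{DOF} studied the question for {\em symmetric concrete Banach spaces}. These are the Banach spaces of distributions which contain the test functions and on which multiplication by test functions, complex conjugation and the affine group act boundedly. They proved affine invariance for the spaces which are preserved by the Beurling transform, and left the general case open. The case of $L^\infty$ was settled later by Tolsa \cite{Tolsa-bilip}, after work of Garnett and Verdera \cite{GV} on Cantor sets: both $\gamma$ and the continuous analytic capacity are invariant, up to constants, even under bilipschitz maps. As far as we know, the general problem has remained open.

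We will see that the answer is negative already for Orlicz spaces, which are symmetric concrete Banach spaces. Let $\Phi:[0,\infty)\to[0,\infty)$ be a convex function with $\Phi(0)=0$ such that
\begin{equation}\label{eqphi}
\Phi(t)/t^p\quad\mbox{is positive and non decreasing, for some $p>2$.}
\end{equation}
The space $L^\Phi$ consists of the functions $f$ with $\int\Phi(c|f|)<\infty$ for some $c>0$. Removability depends only on the values of $\Phi$ near infinity. So \eqref{eqphi} covers the classes $\exp L^q$, $q>0$, for which $\Phi(t)=e^{t^q}$ for large $t$. Recall that $\Phi$ is {\em doubling at infinity} if $\sup_{t\geq1}\Phi(2t)/\Phi(t)<\infty$.

\begin{theorem}\label{teoaff}
Let $\Phi$ satisfy \eqref{eqphi}.
\begin{itemize}
\item[(a)] If $\Phi$ is not doubling at infinity, there is a Cantor set $E$ which is not removable for $L^\Phi$, while $L(E)$ is removable for $L^\Phi$ for every invertible real affine map $L$ which is not a similarity.
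\item[(b)] If $\Phi$ is doubling at infinity, the removable sets for $L^\Phi$ are preserved by all bilipschitz maps of the plane.
\end{itemize}
\end{theorem}

Here similarities may reverse the orientation. The new statement is (a); part (b) is of a classical nature and shows that the hypothesis in (a) is sharp. Notice that locally $L^\infty\subset BMO\subset\exp L\subset L^p$, and that affine invariance fails only for the third of these spaces. Hausdorff measures, Wolff potentials and the curvature of a measure change by bounded factors under an affine map. Hence no criterion which sees these quantities only up to constants can characterize the removable sets for $\exp L^q$.

There is, however, a characterization by positive measures. Let $M$ be the non centered Hardy--Littlewood maximal operator.

\begin{theorem}\label{teopos}
Let $X$ be a function lattice on which $M$ is bounded. A compact set is not removable for $X$ if and only if it supports a positive measure $\mu\neq0$ such that $\CC\mu$ belongs locally to $X$. Moreover, for all compact sets $E,E_1,E_2,\ldots$ with $E\subset\bigcup_jE_j$,
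$$\gamma_{X,+}(E)\leq\gamma_X(E)\leq C\,\gamma_{X,+}(E)\qquad\mbox{and}\qquad\gamma_X(E)\leq C\sum_j\gamma_X(E_j),$$
where $C$ depends only on the norm of $M$ on $X$.
\end{theorem}

This applies to all the spaces $L^\Phi$ above (see \cite{KK}), and to the growth classes $\{f:|f|\leq Cw\}$ defined by a Muckenhoupt weight $w\in A_1$. For $X=L^\infty$ it is the theorem of Tolsa \cite{Tolsa-sem} which solved Painlev\'e's problem. In that case Sarkar \cite{Sarkar} has recently obtained subadditivity with constant one. We use neither of these results. The only deep facts that we need are the $T(1)$ theorem and the weak $(1,1)$ inequality for non doubling measures, and so we also get a proof of $\gamma\leq C\gamma_+$ with no $T(b)$ theorem.

The proof of Theorem \ref{teopos} has two steps. The first is a weighted weak type inequality for the Cauchy transform. We cut the scales into blocks at the places where the averages of the weight grow by a fixed factor, and we treat the contributions of the blocks like martingale differences. Stopping scales of this type, defined through the density of a measure, are used in \cite{Tolsa-cantor}, and truncation at a Lipschitz radius comes from \cite{NTV-Tb}. The second step is an induction on scales over Whitney squares, as in \cite{MTV} and \cite{Tolsa-sem}. In place of the $T(b)$ theorem, we multiply by $e^{-h}$ for a suitable function $h$ with positive real part. Such factors are familiar from Jones' solution of the $\db$ equation \cite{Jones}. The function $h$ is found by duality, in the manner of Davie and {\O}ksendal \cite{DO}.

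In Section \ref{secaff} we prove Theorem \ref{teoaff}, assuming Theorem \ref{teopos}. Section \ref{secprelim} reduces the latter to an estimate for $A_1$ weights, and the two steps just described occupy Sections \ref{secweak} and \ref{seccomp}. Some questions are collected in Section \ref{secopen}.

We write $a\lesssim b$ if $a\leq Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$. Unless otherwise stated, $C$ depends at most on $p$ in Section \ref{secaff}, and on the $A_1$ constant of the weight afterwards. Integrals with no measure indicated are taken with respect to area.

\section{Proof of Theorem \ref{teoaff}}\label{secaff}

Changing $\Phi$ on $[0,1]$, we assume that $\Phi(t)=\Phi(1)\,t^p$ there.

Let us first dispose of (b). In this case $\Phi$ and its complementary function are doubling, and so the Riesz transforms are bounded in $L^\Phi$ (see \cite{KK}). The Fourier transforms of $1/z$ and $1/|z|$ differ by a constant multiple of $\xi/|\xi|$, and both kernels are in $L^p$ near infinity. Thus, for a compactly supported measure $\mu\geq0$, the function $\CC\mu$ is locally in $L^\Phi$ if and only if $\mu*|z|^{-1}\in L^\Phi$. The last condition is preserved when $\mu$ is replaced by its image under a bilipschitz map, and (b) follows from Theorem \ref{teopos}.

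In the rest of the section we suppose that $\Phi$ is not doubling at infinity.

\subsection{A measure on a tripod}

Let $\omega=e^{2\pi i/3}$ and let $Y$ be the union of the segments $[0,\omega^j]$, $j=0,1,2$. Let $\nu$ be the probability measure on $Y$ with density $\frac23(1-|z|)$ with respect to length. For $|\lambda|<1$ we put $L_\lambda z=z+\lambda\bar z$, and we denote by $\nu_\lambda$ the image of $\nu$ under $L_\lambda$.

\begin{lemma}\label{lemtri}
The function $\CC\nu$ is bounded in $\C\setminus Y$. If $0<|\lambda|<1$, then $\CC\nu_\lambda$ is not essentially bounded in any neighborhood of $0$.
\end{lemma}

\begin{proof}
For $z\notin[0,1]$, set
$$F(z)=\int_0^1\frac{1-r}{z-r}\,dr=1+(1-z)\log\frac z{z-1}.$$
This function is bounded away from the origin, and equals $\log|z|+O(1)$ near the origin. If $\tau_j=L_\lambda\omega^j$, we have $\CC\nu_\lambda(z)=\frac23\sum_j\tau_j^{-1}F(z/\tau_j)$. The lemma follows from
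$$\sum_{j=0}^2\frac1{\tau_j}=\sum_{j=0}^2\frac{\omega^{-j}}{1+\lambda\omega^j}=\frac{-3\lambda}{1+\lambda^3}.\qedhere$$
\end{proof}

For $n\geq1$, let $Y_n$ be the set of the $3n$ points $\omega^jr_i$, where $r_i=1-(1-i/n)^{1/2}$ and $1\leq i\leq n$. They split $Y$ into arcs of equal $\nu$-measure, and their mutual distances are at least $1/(2n)$.

\begin{lemma}\label{lemdis}
Let $z\in\C$ and let $y_z$ be a point of $Y_n$ closest to $z$. Then
$$\sum_{y\in Y_n\setminus\{y_z\}}\frac1{|z-y|^2}\lesssim n^2\qquad\mbox{and}\qquad\biggl|\sum_{y\in Y_n\setminus\{y_z\}}\frac1{z-y}\biggr|\lesssim n.$$
\end{lemma}

\begin{proof}
The first estimate holds because the points are $1/(2n)$-separated and lie on three segments. For the second, take $z'$ with $|z-z'|\lesssim1/n$ and $\dist(z',Y)\geq1/n$. On each segment, the distribution functions of $\nu$ and of the uniform probability on $Y_n$ differ by at most $1/n$. Integrating by parts,
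$$\biggl|\frac1{3n}\sum_{y\in Y_n}\frac1{z'-y}-\CC\nu(z')\biggr|\leq\frac1n\int_Y\frac{|dy|}{|z'-y|^2}\lesssim1.$$
So $\sum_{y\in Y_n}(z'-y)^{-1}=O(n)$, by Lemma \ref{lemtri}. The term $y=y_z$ has modulus at most $n$. Replacing $z'$ by $z$ in the other terms changes the sum by at most
$$|z-z'|\sum_{y\neq y_z}\frac1{|z-y|\,|z'-y|}\lesssim n,$$
by Cauchy--Schwarz and the first estimate, applied at $z$ and at $z'$.
\end{proof}

\subsection{The Cantor set}

We define inductively densities $\theta_k$, integers $n_k$ and masses $m_k=m_{k-1}/(3n_k)$, starting from $\theta_0=m_0=1$. We will write
$$\ell_k=\frac{m_k}{\theta_k},\qquad a_k=\frac{\ell_k^2}{m_k}=\frac{m_k}{\theta_k^2}.$$
The $k$-th generation will consist of $1/m_k$ discs of radius $2\ell_k$, and so its area will be $4\pi a_k$. Since $\Phi$ is not doubling and $\Phi(t)/t^2\to\infty$, we can choose $\theta_k$ such that
$$\theta_k\geq100^k\,\theta_{k-1},\qquad\Phi(2\theta_k)\geq4^k\,\Phi(\theta_k),\qquad m_{k-1}\Phi(\theta_k)\geq3\theta_k^2.$$
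Then we let $n_k$ be the least positive integer for which $a_k\Phi(\theta_k)\leq2^{-k}$. The third condition gives $n_k\geq2^k$. Hence $a_k\Phi(\theta_k)\geq2^{-k-1}$, by minimality, and so
\begin{equation}\label{eqak}
a_k\,\Phi(\theta_k)\leq2^{-k},\qquad a_k\,\Phi(2\theta_k)\geq2^{k-1}\qquad\mbox{for $k\geq1$.}
\end{equation}

Set $Z_0=\{0\}$ and $Z_k=Z_{k-1}+\ell_{k-1}Y_{n_k}$. The points of $x+\ell_{k-1}Y_{n_k}$ are the children of $x\in Z_{k-1}$. By induction, the mutual distances between the points of $Z_k$ are at least
\begin{equation}\label{eqsep}
d_k:=\frac{\ell_{k-1}}{2n_k}=\frac{3m_k}{2\theta_{k-1}}\geq100^k\,\ell_k.
\end{equation}
For $x\in Z_k$, let $\Delta_x$ be the closed disc with center $x$ and radius $2\ell_k$. It contains the discs of the children of $x$. We define
$$E=\bigcap_{k\geq0}\,\bigcup_{x\in Z_k}\Delta_x,$$
and we let $\sigma$ be the probability measure on $E$ with $\sigma(\Delta_x)=m_k$ for $x\in Z_k$. The set $E$ has zero area. We denote by $\sigma_x$ the restriction of $\sigma$ to $\Delta_x$.

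\begin{lemma}\label{lemnonrem}
We have $\CC\sigma\in L^\Phi$. In particular, $E$ is not removable for $L^\Phi$.
\end{lemma}

\begin{proof}
The sets $V_k=\{z:\dist(z,Z_k)\leq4\ell_k\}$ decrease to $E$. Outside $V_0$ we have $|\CC\sigma(z)|\lesssim1/|z|$, which is harmless because $p>2$.

Let $z\in V_k\setminus V_{k+1}$. For $0\leq j\leq k$, let $x_j$ be the point of $Z_j$ with $|z-x_j|\leq4\ell_j$, and let $x_{k+1}$ be a child of $x_k$ closest to $z$. By \eqref{eqsep}, for $j<k$ too, $x_{j+1}$ is the child of $x_j$ closest to $z$. We write
$$\sigma=\sum_{j=0}^k(\sigma_{x_j}-\sigma_{x_{j+1}})+\sigma_{x_{k+1}}.$$
If $y\neq x_{j+1}$ is a child of $x_j$, then $|z-y|\geq d_{j+1}/2\geq4\ell_{j+1}$, and thus
$$\CC\sigma_y(z)=\frac{m_{j+1}}{z-y}+O\biggl(\frac{m_{j+1}\ell_{j+1}}{|z-y|^2}\biggr).$$
Summing over these $y$ with the help of Lemma \ref{lemdis} and \eqref{eqsep}, we get
$$|\CC(\sigma_{x_j}-\sigma_{x_{j+1}})(z)|\lesssim\frac{m_{j+1}}{d_{j+1}}+\frac{m_{j+1}\ell_{j+1}}{d_{j+1}^2}\lesssim\theta_j.$$
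As $\sum_{j\leq k}\theta_j\leq2\theta_k$, there is an absolute constant $c>0$ such that
$$c\,|\CC\sigma(z)|\leq\max\biggl(\theta_k,\ \frac{\theta_{k+1}\,\ell_{k+1}}{|z-x_{k+1}|}\biggr).$$
Since $|z-x_{k+1}|>4\ell_{k+1}$, from \eqref{eqphi} we obtain
$$\Phi(c\,|\CC\sigma(z)|)\leq\Phi(\theta_k)+\Phi(\theta_{k+1})\,\frac{\ell_{k+1}^p}{|z-x_{k+1}|^p}.$$
The integral of the right side over $V_k\setminus V_{k+1}$ is at most a constant times $a_k\Phi(\theta_k)+a_{k+1}\Phi(\theta_{k+1})$. This is summable by \eqref{eqak}.
\end{proof}

\subsection{The affine images of $E$}

Similarities preserve removability (for a reflection, use $\overline{f(\bar z)}$). Every other invertible affine map is of the form $S\circ L_\lambda$, where $S$ is a similarity and $0<|\lambda|<1$. So the next lemma completes the proof of Theorem \ref{teoaff}.

\begin{lemma}
If $0<|\lambda|<1$, then $L_\lambda(E)$ is removable for $L^\Phi$.
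\end{lemma}

\begin{proof}
Write $L=L_\lambda$ and suppose that $L(E)$ is not removable. By Theorem \ref{teopos}, it supports a positive measure $\mu\neq0$ with $\CC\mu\in L^\Phi$. Multiplying $\mu$ by a constant, we may assume that $\int\Phi(|\CC\mu|)\leq1$.

Let $B=B(0,8)$. By \eqref{eqsep}, for large $k$ the discs $Lx+\ell_kB$, $x\in Z_k$, are pairwise disjoint. We consider only such $k$. For $x\in Z_k$, put
$$f_x(\zeta)=\frac1{\theta_k}\,\CC\mu(Lx+\ell_k\zeta),\qquad\zeta\in B.$$
Then $\db f_x=\pi\mu_x$ in $B$, where $\mu_x$ is the image of $m_k^{-1}\mu|_{L(\Delta_x)}$ under $z\mapsto(z-Lx)/\ell_k$. This measure is supported in $B(0,4)$.

For $y\in E$, let $x_k(y)$ be the point $x\in Z_k$ with $y\in\Delta_x$, and set
$$\ve_k(y)=\int_B\bigl(|f_{x_k(y)}|-2\bigr)_+.$$
By convexity, $\Phi(\theta_kt)\geq\frac t2\,\Phi(2\theta_k)$ for $t\geq2$. Therefore,
$$1\geq\sum_{x\in Z_k}\ell_k^2\int_B\Phi(\theta_k|f_x|)\geq\frac12\,a_k\,\Phi(2\theta_k)\int\ve_k\,d\sigma.$$
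By \eqref{eqak}, $\int\ve_k\,d\sigma\leq2^{2-k}$. Thus $\ve_k\to0$ in $L^1(\sigma)$ and $\sigma$-a.e.

Integrating $f_x$ along the circles $|\zeta|=r$ and averaging over $5<r<6$, we find that
$$\frac{\mu(L(\Delta_x))}{\sigma(\Delta_x)}=\|\mu_x\|\lesssim\int_B|f_x|\lesssim1+\ve_k(y)\qquad\mbox{for $y\in E\cap\Delta_x$.}$$
We sum this over the discs $\Delta_x$ contained in a fixed disc of the construction and let $k\to\infty$. It follows that $\mu$ is the image under $L$ of $b\,\sigma$, for some bounded function $b\geq0$ which is not zero $\sigma$-a.e.

By martingale convergence, there is a point $y\in E$ such that, with $x_k=x_k(y)$,
$$b(y)>0,\qquad\ve_k(y)\to0,\qquad\frac1{m_k}\int_{\Delta_{x_k}}|b-b(y)|\,d\sigma\to0.$$
The image of $m_k^{-1}\sigma_{x_k}$ under $z\mapsto(z-x_k)/\ell_k$ tends weakly to $\nu$, because $n_{k+1}\to\infty$ and $\ell_{k+1}/\ell_k\to0$. Hence $\mu_{x_k}\to b(y)\,\nu_\lambda$ weakly. Since $\ve_k(y)\to0$, a subsequence of $\{f_{x_k}\}$ converges in the sense of distributions to a function $f$ with $|f|\leq2$ in $B$. Then $\db f=\pi\,b(y)\,\nu_\lambda$, and so $f-b(y)\,\CC\nu_\lambda$ is analytic in $B$. Thus $\CC\nu_\lambda$ is bounded near $0$, which contradicts Lemma \ref{lemtri}.
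\end{proof}

\section{Preliminaries for the proof of $\gamma_X\approx\gamma_{X,+}$}\label{secprelim}

A positive locally integrable function $w$ belongs to $A_1$ if $Mw\leq[w]\,w$ a.e.\ for some constant $[w]$. We write $\|g\|_w=\int|g|\,w$. For a compact set $E$ we define
\begin{align*}
\gamma_{w,+}(E)&=\sup\bigl\{\mu(E):\ \mu\geq0,\ \supp\mu\subset E,\ |\CC\mu|\leq w\mbox{ a.e.}\bigr\},\\
\Gamma_w(E)&=\inf\bigl\{\|\db\psi\|_w:\ 1-\psi\in C_c^\infty(\C),\ |\psi|\leq1,\ \psi=0\mbox{ near }E\bigr\}.
\end{align*}
The functions $\psi$ are complex valued. Taking products and using compactness, we see that
\begin{equation}\label{eqsub}
\Gamma_w(E)\leq\sum_j\Gamma_w(E_j)\qquad\mbox{if }E\subset\bigcup_jE_j.
\end{equation}
In Sections \ref{secweak} and \ref{seccomp} we will prove the following.

\begin{theorem}\label{teow}
If $w\in A_1$ and $E$ is compact, then $\Gamma_w(E)\lesssim\gamma_{w,+}(E)$.
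\end{theorem}

\begin{proof}[\bf Proof of Theorem \ref{teopos} using Theorem \ref{teow}]
Given $f\in X$, $f\neq0$, consider the weight of Rubio de Francia \cite{Rubio},
$$w=\sum_{j\geq0}\frac{M^j|f|}{(2\|M\|_{X\to X})^j}.$$
It satisfies $|f|\leq w$, $\|w\|_X\leq2\|f\|_X$ and $Mw\leq2\|M\|_{X\to X}\,w$. Observe also that $X$ contains the characteristic function of each disc, since $Mf$ is locally bounded below.

Let $f\neq0$ be as in the definition of $\gamma_X(E)$, extended by $0$ on $E$. If $\psi$ is as in the definition of $\Gamma_w(E)$, then $\pi f'(\infty)=\int f\,\db\psi$. So $|f'(\infty)|\leq\Gamma_w(E)$. By \eqref{eqsub} and Theorem \ref{teow},
$$|f'(\infty)|\lesssim\sum_j\gamma_{w,+}(E_j)\leq2\sum_j\gamma_{X,+}(E_j).$$
Since $\gamma_{X,+}\leq\gamma_X$ trivially, all the inequalities in Theorem \ref{teopos} follow.

If $E$ supports a positive measure $\mu\neq0$ with $\CC\mu$ locally in $X$, then $E$ is not removable, by Liouville's theorem. Suppose now that there is no such measure. Let $f\neq0$ be analytic in $U\setminus E$, equal to $0$ elsewhere, and in $X$. With $w$ as above, we have $\gamma_{w+1,+}(E)=0$, and thus $\Gamma_{w+1}(E)=0$. Take admissible functions $\psi_n$ with $\|\db\psi_n\|_{w+1}\to0$. Then $\psi_n-1=\pi^{-1}\CC(\db\psi_n)\to0$ in $L^1_{loc}$. Since $|\psi_n|\leq1$, we get $f\psi_n\to f$ in $L^1_{loc}(U)$, while $\db(f\psi_n)=f\,\db\psi_n\to0$ in $L^1(U)$. By Weyl's lemma, $f$ coincides a.e.\ with a function analytic in $U$.
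\end{proof}

From now on we replace $w$ by the comparable weight $Mw$. So $w$ is lower semicontinuous and, writing $w_B$ for its mean over $B$,
\begin{equation}\label{eqa1}
w_B\leq[w]\,w(z)\qquad\mbox{for every disc $B$ and every $z\in B$.}
\end{equation}
The weights $w+t$, $t\geq0$, satisfy \eqref{eqa1} with the same constant. If $B$ is a disc or a square of diameter $r$, then
\begin{equation}\label{eqloc}
\frac1r\int_B\frac{w(z)}{|z-y|}\,dz\lesssim w(y)+w_B\qquad\mbox{for all $y\in\C$,}
\end{equation}
where $dz$ denotes area. This is clear if $y\notin2B$. If $y\in2B$, split the integral into dyadic annuli around $y$ and use \eqref{eqa1}.

For $r\geq0$, let $K_r(z)=\bar z/\max(|z|,r)^2$ and $\CC_r\sigma=K_r*\sigma$. Thus $\CC_0=\CC$, and for $r>0$ the number $\CC_r\sigma(z)$ is the mean of $\CC\sigma$ over $B(z,r)$. For a bounded function $g$ with compact support, we set
$$P_rg(z)=\int\frac{r\,|g(y)|}{(r+|z-y|)^2}\,dy,\qquad Tg(z)=\sup_{r>0}\bigl(|\CC_rg(z)|+P_rg(z)\bigr).$$
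The function $Tg$ is lower semicontinuous, tends to $0$ at infinity, and majorizes $|\CC g|$. Differentiating the kernels we get, for $r>0$,
\begin{gather}
|\nabla_{z,r}\,\CC_rg(z)|+|\nabla_{z,r}\,P_rg(z)|\lesssim\frac{P_rg(z)}r,\label{eqgrad}\\
|\db_z\,\CC_rg(z)|+|\partial_r\,\CC_rg(z)|\lesssim\frac1{r^2}\int_{B(z,r)}|g|.\label{eqdbar}
\end{gather}
If $|z-z'|\lesssim r\approx r'$, then $P_rg(z)\approx P_{r'}g(z')$, and so by \eqref{eqgrad},
\begin{equation}\label{eqmove}
|\CC_rg(z)|+P_rg(z)\approx|\CC_{r'}g(z')|+P_{r'}g(z').
\end{equation}

The following result is well known.

\begin{theoremA}
Let $\nu$ be a compactly supported positive measure such that $|\CC\nu|\leq A$ a.e.\ with respect to area. Then, for all $g$ as above and $s>0$,
$$\nu(\{Tg>s\})\leq C\,A\,\frac{\|g\|_{L^1}}s,$$
where $C$ is an absolute constant.
\end{theoremA}

Indeed, $\nu(B(z,r))\lesssim Ar$ for all discs, and the truncated Cauchy transforms of $\nu$ are $O(A)$ everywhere. By the $T(1)$ theorem \cite{NTV-T1}, the Cauchy operator is bounded in $L^2(\nu)$ with norm $O(A)$. Hence the maximal Cauchy transform maps finite measures into $L^{1,\infty}(\nu)$ with norm $O(A)$ \cite{NTV-weak}; see also \cite{Tolsa-book} for both facts. The rest of $Tg$ is dominated by $\sup_rr^{-1}\int_{B(z,r)}|g|$, which is of weak type by the $5r$ covering theorem.

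\section{Proof of the weighted weak type inequality}\label{secweak}

\subsection{The main lemma}

In this section we extend Theorem A to $A_1$ weights.

\begin{lemma}\label{mainlem}
Let $\mu$ be a positive Radon measure such that $\mu=\db f$ for some function $f$ with $|f|\leq w$. Then, for all $g\in C_c^\infty(\C)$ and $s>0$,
$$\mu(\{Tg>s\})\lesssim\frac{\|g\|_w}s.$$
\end{lemma}

We start with some reductions. By homogeneity, it is enough to consider $s=5$. We may replace $w$ by $w+\ve$ and let $\ve\to0$ at the end. So, multiplying $w$ and $\mu$ by a constant, we assume that $1<\inf w<2$. Testing $\mu=\db f$ against a bump function gives
\begin{equation}\label{eqgrowth}
\mu(B(z,r))\lesssim r\,w_{B(z,2r)}.
\end{equation}
If $\varphi$ is a standard cutoff equal to $1$ on $B(0,R)$ and supported in $B(0,2R)$, then $\CC(\varphi\mu)=\pi\varphi f-\CC(f\,\db\varphi)$. For large $R$ we have $w_{B(0,2R)}\lesssim1$, and so $|\CC(\varphi\mu)|\lesssim w$ by \eqref{eqloc}. Therefore we may also assume that $\mu$ has compact support and that $|\CC\mu|\leq w$ a.e.

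\subsection{The stopping radii}

For $k\geq0$, consider the open set $\Omega_k=\{w>2^k\}$. We have $\Omega_0=\C$, and $\Omega_k\neq\C$ for $k\geq1$. Put
$$\rho_k(z)=\frac1{10}\,\dist(z,\C\setminus\Omega_k)\quad\mbox{for $k\geq1$,}\qquad\rho_0=\rho_1+1+8\|g\|_{L^1}.$$
These functions are $\frac1{10}$-Lipschitz, and they decrease to $0$ pointwise because $w$ is finite a.e. Notice that $|\CC_rg(z)|+P_rg(z)\leq1/4$ if $r\geq\rho_0(z)$. By \eqref{eqa1},
\begin{equation}\label{eqlevel}
w_{B(z,r)}\lesssim2^k\qquad\mbox{if }r\geq\rho_{k+1}(z),
\end{equation}
where for $r=0$ the left side means $w(z)$. We denote
$$g_k=g\,\chi_{\Omega_k},\qquad e_k=2^k\|g_k\|_{L^1},\qquad\mbox{so that}\quad\sum_{k\geq0}e_k\leq2\|g\|_w.$$
Since $B(z,\rho_k(z))\subset\Omega_k$, and $K_r=K_{r'}$ outside the disc of radius $\max(r,r')$,
\begin{equation}\label{eqdiff}
\CC_rg(z)-\CC_{r'}g(z)=\CC_rg_k(z)-\CC_{r'}g_k(z)\qquad\mbox{if }r,r'\leq\rho_k(z).
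\end{equation}
The $k$-th block of scales is controlled by the lower semicontinuous function
$$N_k(z)=\sup_{r>\rho_{k+1}(z)}\bigl(|\CC_rg_k(z)|+P_rg_k(z)\bigr).$$

\begin{lemma}\label{lemblock}
For $s>0$ we have $\mu(\{N_k>s\})\lesssim e_k/s$.
\end{lemma}

\begin{proof}
Write $\rho=\rho_{k+1}$. Let $\lambda_y$ be the normalized area measure on $B(y,\rho(y))$, or $\delta_y$ if $\rho(y)=0$, and set $\nu=\int\lambda_y\,d\mu(y)$. For a.e.\ $z$,
$$\CC\nu(z)=\int K_{\rho(y)}(z-y)\,d\mu(y).$$
If $K_{\rho(y)}(z-y)\neq K_{\rho(z)}(z-y)$, then $|z-y|<\max(\rho(y),\rho(z))$. This forces $\rho(y)\approx\rho(z)>0$ and $|z-y|<2\rho(z)$. Hence $\CC\nu(z)=\CC\mu(z)$ if $\rho(z)=0$, and otherwise
$$|\CC\nu(z)|\lesssim|\CC_{\rho(z)}\mu(z)|+\frac{\mu(B(z,2\rho(z)))}{\rho(z)}.$$
In both cases $|\CC\nu(z)|\lesssim2^k$, by \eqref{eqgrowth} and \eqref{eqlevel}. If $N_k(y)>s$, then \eqref{eqmove} shows that $Tg_k>cs$ holds $\lambda_y$-a.e. So, by Theorem A,
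$$\mu(\{N_k>s\})\leq\nu(\{Tg_k>cs\})\lesssim\frac{e_k}s.\qedhere$$
\end{proof}

\subsection{The increments}

Weak type estimates cannot simply be added, and we need some cancellation between the blocks. Let
$$H_k(z)=\CC_{\rho_k(z)}g(z),\qquad O_k=\{N_k>1\}.$$
The set $O_k$ is open and bounded, and $\mu(O_k)\lesssim e_k$. The next lemma says that $H_{k+1}-H_k$, once modified on $O_k$, behaves like a martingale difference with respect to $\mu$.

\begin{lemma}\label{leminc}
There is a function $D_k$, equal to $H_{k+1}-H_k$ outside $O_k$ and to $0$ outside $\Omega_k$, such that
\begin{equation}\label{eqinc1}
|D_k|\lesssim1,\qquad\int|D_k|^2\,d\mu\lesssim e_k.
\end{equation}
Moreover, if $b$ is locally Lipschitz in $\Omega_k$, with $|b|\leq1$ and $|\nabla b|\leq1/\rho_k$, then
\begin{equation}\label{eqinc2}
\biggl|\int b\,D_k\,d\mu\biggr|\lesssim e_k.
\end{equation}
\end{lemma}

\begin{proof}
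Consider the $\frac1{10}$-Lipschitz function
$$\rho=\min\Bigl(\rho_k,\ \max\bigl(\rho_{k+1},\,\tfrac1{10}\dist(\cdot,\C\setminus O_k)\bigr)\Bigr),$$
and define $D_k(z)=\CC_{\rho(z)}g(z)-\CC_{\rho_k(z)}g(z)$. We have $\rho=\rho_{k+1}$ outside $O_k$, and $\rho=\rho_k=0$ outside $\Omega_k$. By \eqref{eqdiff}, $|D_k|\leq2N_k$.

Let $z\in O_k$ with $D_k(z)\neq0$. Then $0<\rho(z)<\rho_k(z)$, and there is $z'\notin O_k$ with $|z-z'|\leq10\rho(z)$. For $r\geq\rho(z)$ we have $\rho_{k+1}(z')\leq2\rho(z)<3r$. So \eqref{eqmove}, with $r'=3r$, gives $|\CC_rg_k(z)|\lesssim N_k(z')\leq1$. Therefore $|D_k|\lesssim\min(N_k,1)$ everywhere, and by Lemma \ref{lemblock},
$$\int|D_k|^2\,d\mu\lesssim\int_0^1s\,\mu(\{N_k>s\})\,ds\lesssim e_k.$$

We turn to \eqref{eqinc2}. The function $(z,r)\mapsto\CC_rg(z)$ is smooth up to $r=0$, with bounded gradient. So $D_k$ is Lipschitz and $D_k/\rho_k$ is bounded in $\Omega_k$, with constants depending on $g$. Also, $D_k(z)=0$ unless $B(z,\rho_k(z))$ meets $\supp g$. Hence $bD_k$, extended by $0$, is a Lipschitz function with compact support, and
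\begin{equation}\label{eqparts}
\biggl|\int bD_k\,d\mu\biggr|=\frac1\pi\biggl|\int\CC\mu\;\db(bD_k)\biggr|\lesssim\int_{\Omega_k}\Bigl(|\db D_k|+\frac{|D_k|}{\rho_k}\Bigr)\,w.
\end{equation}
For $0\leq t\leq1$, let $\tau_t=(1-t)\rho+t\rho_k$, and let $G_t(z)$ be the mean of $|g_k|$ over $B(z,\tau_t(z))$, or $|g_k(z)|$ if $\tau_t(z)=0$. By \eqref{eqdbar} and the chain rule, a.e.\ in $\Omega_k$ we have
$$|\db D_k|\lesssim G_0+G_1,\qquad\frac{|D_k|}{\rho_k}\lesssim\int_0^1G_t\,dt.$$
If $y\in B(z,\tau_t(z))$, then $\tau_t(y)\approx\tau_t(z)$ and $z\in B(y,2\tau_t(y))$. Since $\tau_t\geq\rho_{k+1}$, Fubini's theorem and \eqref{eqlevel} yield
$$\int G_t\,w\lesssim\int|g_k(y)|\,w_{B(y,2\tau_t(y))}\,dy\lesssim e_k.$$
Together with \eqref{eqparts}, this proves \eqref{eqinc2}.
\end{proof}

\subsection{Proof of Lemma \ref{mainlem}}

First we remove the set $O=\{\sup_rP_rg>1/2\}$. Each point of $O$ is the center of a disc $B$, of radius $r$ say, with $\int_B|g|\gtrsim r$. By \eqref{eqgrowth} and \eqref{eqa1},
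$$\mu(5B)\lesssim r\,\inf_Bw\lesssim\int_B|g|\,w.$$
The $5r$ covering theorem gives $\mu(O)\lesssim\|g\|_w$.

Next we estimate $\sup_k|H_k|$. Fix a smooth function $\Theta:\C\to[0,1]$ with $\Theta(\zeta)=0$ for $|\zeta|\leq1/4$ and $\Theta(\zeta)=1$ for $|\zeta|\geq1/2$. With the convention $P_0g=0$, put
$$u_j(z)=|H_j(z)|+P_{\rho_j(z)}g(z),\qquad\eta_k=\min_{0\leq j\leq k}\,\min\bigl(1,(2-u_j)_+\bigr).$$
The sequence $\eta_k$ is non increasing, $\eta_0=1$, and $\Theta(H_0)=0$. By \eqref{eqgrad}, for $j\leq k$ we have $|\nabla u_j|+|\nabla H_j|\lesssim1/\rho_j\leq1/\rho_k$ a.e.\ in $\Omega_k\cap\{u_j<2\}$. Since $\eta_k=0$ where $u_k\geq2$, the function $b_k=\eta_k\cdot(\partial\Theta)(H_k)$ satisfies $|b_k|\lesssim1$ and $|\nabla b_k|\lesssim1/\rho_k$ in $\Omega_k$. By Taylor's formula outside $O_k$, and by \eqref{eqinc1} on $O_k$,
$$\eta_k\bigl(\Theta(H_{k+1})-\Theta(H_k)\bigr)\leq2\re(b_kD_k)+C|D_k|^2+C\chi_{O_k}.$$
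By Lemma \ref{leminc}, the integral of the right side with respect to $\mu$ is at most $Ce_k$. So the function
$$S_n=\sum_{k=0}^{n-1}\eta_k\bigl(\Theta(H_{k+1})-\Theta(H_k)\bigr)=\sum_{k=1}^n(\eta_{k-1}-\eta_k)\,\Theta(H_k)+\eta_n\Theta(H_n)$$
satisfies $\int S_n\,d\mu\lesssim\|g\|_w$. The second expression shows that $S_n\geq0$.

Suppose that $z\notin O$ and that $|H_j(z)|>2$ for some $j\leq n$. Then $\eta_n(z)=0$. Whenever $\eta_k(z)<\eta_{k-1}(z)$ we have $u_k(z)>1$, so that $|H_k(z)|>1/2$ and $\Theta(H_k(z))=1$. Thus $S_n(z)=1$. Letting $n\to\infty$, we conclude that
$$\mu\bigl(\{\textstyle\sup_k|H_k|>2\}\setminus O\bigr)\lesssim\|g\|_w.$$

Finally, let $z$ be outside $O$ and all the sets $O_k$, with $\sup_k|H_k(z)|\leq2$. If $0<r\leq\rho_0(z)$, then $\rho_{k+1}(z)<r\leq\rho_k(z)$ for some $k$, and \eqref{eqdiff} gives
$$|\CC_rg(z)|\leq|H_k(z)|+2N_k(z)\leq4.$$
Hence $Tg(z)\leq5$. As $\sum_k\mu(O_k)\lesssim\sum_ke_k\lesssim\|g\|_w$, the lemma is proved. \qed

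\section{Proof of $\Gamma_w\lesssim\gamma_{w,+}$}\label{seccomp}

We will pass through the intermediate quantity
$$\Lambda_w(E)=\inf\bigl\{\|\db h\|_w:\ h\in C_c^\infty(\C),\ \re h\geq0\mbox{ in }\C,\ \re h\geq1\mbox{ on }E\bigr\}.$$

\subsection{Functions with positive real part}

\begin{lemma}\label{lemdual}
Let $E$ be compact.
\begin{itemize}
\item[(a)] If $g\in C_c^\infty(\C)$ and $Tg>s>0$ on $E$, then $\Lambda_w(E)\lesssim\|g\|_w/s$.
\item[(b)] $\Lambda_w(E)\lesssim\gamma_{w,+}(E)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For a real continuous function $u$ with compact support, set
$$p(u)=\inf\bigl\{\|\db h\|_w:\ h\in C_c^\infty(\C),\ \re h\geq u\mbox{ in }\C\bigr\}.$$
This is a finite sublinear functional, and $p(u)=0$ if $u\leq0$. Take $u_0$ with $\chi_E\leq u_0\leq\chi_{\{Tg>s\}}$. By the Hahn--Banach theorem, there is a linear functional which is dominated by $p$ and agrees with $p$ at $u_0$. It is positive, and so it is given by a Radon measure $\mu\geq0$. For $h\in C_c^\infty(\C)$ we have $\int\re h\,d\mu\leq\|\db h\|_w$, and multiplying $h$ by a unimodular constant, $|\int h\,d\mu|\leq\|\db h\|_w$. By duality in $L^1(w)$, $\mu=\db f$ with $|f|\leq w$. Then Lemma \ref{mainlem} gives
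$$\Lambda_w(E)\leq p(u_0)=\int u_0\,d\mu\leq\mu(\{Tg>s\})\lesssim\frac{\|g\|_w}s.$$

(b) We argue in the same way with the real continuous functions on $E$ and
$$p(u)=\inf\bigl\{\|g\|_w:\ g\in C_c^\infty(\C),\ \re\CC g\geq u\mbox{ on }E\bigr\}.$$
We get a positive measure $\mu$ on $E$ with $\mu(E)=p(1)$ and
$$\biggl|\int g\;\CC\mu\biggr|=\biggl|\int\CC g\,d\mu\biggr|\leq\|g\|_w\qquad\mbox{for all }g\in C_c^\infty(\C).$$
So $|\CC\mu|\leq w$ a.e., and $p(1)\leq\gamma_{w,+}(E)$. Since $Tg\geq|\CC g|$, part (a) shows that $\Lambda_w(E)\lesssim p(1)$.
\end{proof}

\subsection{Localization}

\begin{lemma}\label{lemloc}
Let $E$ be a compact subset of a square $Q$, and let $\psi_0$ be admissible for $\Gamma_w(E)$. There is another admissible function $\psi$ with $\supp(1-\psi)\subset2Q$ and
$$\|\db\psi\|_w\lesssim\|\db\psi_0\|_{w+w_{2Q}}.$$
\end{lemma}

\begin{proof}
Let $\varphi$ be smooth and supported in $2Q$, with $0\leq\varphi\leq1$, $\varphi=1$ near $Q$, and $|\nabla\varphi|\lesssim1/\ell(Q)$, where $\ell(Q)$ is the side length. The function $\psi=1-\varphi+\varphi\psi_0$ is admissible. Since $\psi_0-1=\pi^{-1}\CC(\db\psi_0)$,
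$$|\db\psi(z)|\lesssim|\db\psi_0(z)|+\frac{\chi_{2Q}(z)}{\ell(Q)}\int\frac{|\db\psi_0(y)|}{|z-y|}\,dy.$$
It remains to integrate against $w$ and to use \eqref{eqloc}.
\end{proof}

\subsection{The induction on scales}

In view of Lemma \ref{lemdual}(b), the next result completes the proof of Theorem \ref{teow}.

\begin{lemma}
For every compact set $E$, we have $\Gamma_w(E)\lesssim\Lambda_w(E)$.
\end{lemma}

\begin{proof}
Fix $\ve>0$ and a finite family of closed dyadic squares of the same side length $\delta$. Let $\mathcal F$ be the collection of the non empty unions of these squares, and put
$$K=\sup\biggl\{\frac{\Gamma_{w+t}(F)}{\Lambda_{w+t}(F)}:\ F\in\mathcal F,\ t\geq\ve\biggr\}.$$
This number is finite. Indeed, $\Gamma_{w+t}(F)\leq C_F(1+t)$. Also $\Lambda_{w+t}(F)\geq c_F\,t$, because any admissible $h$ satisfies $\mathrm{area}(F)\leq\int_F|h|\leq C_F\|\db h\|_{L^1}$. We claim that $K\lesssim1$.

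Fix $F\in\mathcal F$ and $v=w+t$, with $t\geq\ve$. Take $h$ admissible for $\Lambda_v(F)$ with $\|\db h\|_v\leq2\Lambda_v(F)$. Let $g=\pi^{-1}\db h$, so that $h=\CC g$, and consider the bounded open set
$$U=\{Tg>s\},$$
where $0<s<1/400$ is an absolute constant to be fixed below. Let $R$ be one of the squares of side $\delta$ which form $F$. If $z\in10R$, then $R\subset B(z,10\delta)$. Since $\re h\geq\chi_R$, we get $\re\CC_{10\delta}\,g(z)\geq1/(100\pi)>s$. Thus $10R\subset U$, and $R$ is contained in a maximal dyadic square $Q$ with $10Q\subset U$.

Let $Q_1,\ldots,Q_n$ be the maximal squares obtained in this way, and let $F_i\in\mathcal F$ be the union of the squares $R$ of $F$ contained in $Q_i$. The distance from any point of $3Q_i$ to $\C\setminus U$ is comparable to $\ell(Q_i)$. In particular, the squares $3Q_i$ have bounded overlap. Let $g_i=\varphi_ig$, where $\varphi_i$ is smooth and $\chi_{2Q_i}\leq\varphi_i\leq\chi_{3Q_i}$. For $z\in Q_i$ and $r=\ell(Q_i)$, comparing the kernels and then using \eqref{eqmove} with a point $z'\notin U$, we obtain
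$$|\CC(g-g_i)(z)|\lesssim|\CC_rg(z)|+P_rg(z)\lesssim Tg(z')\leq s.$$
We fix $s$ so that the left side is at most $1/2$. Then $|\CC g_i|\geq1/2$ on $F_i$.

The weight $v_i=v+v_{2Q_i}$ is one of those appearing in the definition of $K$, and $v_i\lesssim v$ on $3Q_i$ by \eqref{eqa1}. From Lemma \ref{lemdual}(a) we deduce that
$$\Gamma_{v_i}(F_i)\leq K\,\Lambda_{v_i}(F_i)\lesssim K\,\|g_i\|_{v_i}\lesssim K\int_{3Q_i}|g|\,v.$$
So Lemma \ref{lemloc} provides functions $\psi_i$, admissible for $\Gamma_v(F_i)$, such that
$$\supp(1-\psi_i)\subset2Q_i,\qquad\sum_i\|\db\psi_i\|_v\lesssim K\,\|g\|_v\lesssim K\,\Lambda_v(F).$$
The compact set $\bigcup_i2Q_i$ is contained in $U$. By Lemma \ref{lemdual}(a) again, there is $H\in C_c^\infty(\C)$ such that
$$\re H\geq0\ \mbox{ in }\C,\qquad\re H\geq1\ \mbox{ on }\bigcup_i2Q_i,\qquad\|\db H\|_v\lesssim\Lambda_v(F).$$
For $A>0$, the function
$$\psi=e^{-AH}\,\prod_{i=1}^n\psi_i$$
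is admissible for $\Gamma_v(F)$. All its factors are bounded by $1$, and the first one is bounded by $e^{-A}$ on the support of each $\db\psi_i$. Therefore,
$$\Gamma_v(F)\leq A\,\|\db H\|_v+e^{-A}\sum_i\|\db\psi_i\|_v\leq C_1\bigl(A+e^{-A}K\bigr)\,\Lambda_v(F),$$
where $C_1\geq1$ depends only on $[w]$. Taking the supremum over $F$ and $t$, and choosing $A=\log(2C_1)$, we get $K\leq C_1A+K/2$. This proves the claim.

Now let $E$ be any non empty compact set, and let $h$ be admissible for $\Lambda_w(E)$. If $\delta$ is small, $2h$ is admissible for the union $F$ of the dyadic squares of side $\delta$ which meet $E$. Hence
$$\Gamma_w(E)\leq\Gamma_{w+\ve}(F)\lesssim\Lambda_{w+\ve}(F)\leq2\,\|\db h\|_{w+\ve}.$$
We let $\ve\to0$ and take the infimum over $h$.
\end{proof}

\section{Open problems}\label{secopen}

\noindent{\bf 1) Rearrangement invariant spaces.}
Theorem \ref{teoaff} decides the question of affine invariance for the Orlicz spaces satisfying \eqref{eqphi}. Which rearrangement invariant spaces have affine invariant removable sets? Boundedness of the Beurling transform is sufficient, and $L^\infty$ shows that it is not necessary.

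\medskip
\noindent{\bf 2) Maps which preserve removability.}
The only affine maps which preserve the removable sets for $\exp L^q$ are the similarities. Must a bilipschitz map of the plane with this property be a similarity too?

\medskip
\noindent{\bf 3) Higher dimensions.}
Does Theorem \ref{teopos} hold for harmonic functions in $\R^d$ with gradient in $X$? The argument in Section \ref{seccomp} depends on the chain rule for $\db$, and we do not know what should replace the factor $e^{-AH}$ for the Riesz kernels.

\begin{thebibliography}{NTV3}

\bibitem[Bj]{Bjorn} A. Bj\"orn, {\em Removable singularities for weighted Bergman spaces}, Czechoslovak Math. J. 56 (2006), 179--227.

\bibitem[D{\O}]{DO} A. M. Davie and B. {\O}ksendal, {\em Analytic capacity and differentiability properties of finely harmonic functions}, Acta Math. 149 (1982), 127--152.

\bibitem[DOF]{DOF} T. Dowling and A. G. O'Farrell, {\em Affine transformations and analytic capacities}, Trans. Amer. Math. Soc. 347 (1995), 2643--2655.

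\bibitem[GV]{GV} J. Garnett and J. Verdera, {\em Analytic capacity, bilipschitz maps and Cantor sets}, Math. Res. Lett. 10 (2003), 515--522.

\bibitem[He]{Hedberg} L. I. Hedberg, {\em Removable singularities and condenser capacities}, Ark. Mat. 12 (1974), 181--201.

\bibitem[Jo]{Jones} P. W. Jones, {\em $L^\infty$ estimates for the $\db$ problem in a half-plane}, Acta Math. 150 (1983), 137--152.

\bibitem[Ka]{Kaufman} R. Kaufman, {\em Hausdorff measure, BMO, and analytic functions}, Pacific J. Math. 102 (1982), 369--371.

\bibitem[KK]{KK} V. Kokilashvili and M. Krbec, {\em Weighted inequalities in Lorentz and Orlicz spaces}, World Scientific, 1991.

\bibitem[MTV]{MTV} J. Mateu, X. Tolsa and J. Verdera, {\em The planar Cantor sets of zero analytic capacity and the local $T(b)$-theorem}, J. Amer. Math. Soc. 16 (2003), 19--28.

\bibitem[NTV1]{NTV-T1} F. Nazarov, S. Treil and A. Volberg, {\em Cauchy integral and Calder\'on--Zygmund operators on nonhomogeneous spaces}, Internat. Math. Res. Notices 1997, no. 15, 703--726.

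\bibitem[NTV2]{NTV-weak} F. Nazarov, S. Treil and A. Volberg, {\em Weak type estimates and Cotlar inequalities for Calder\'on--Zygmund operators on nonhomogeneous spaces}, Internat. Math. Res. Notices 1998, no. 9, 463--487.

\bibitem[NTV3]{NTV-Tb} F. Nazarov, S. Treil and A. Volberg, {\em The $Tb$-theorem on non-homogeneous spaces that proves a conjecture of Vitushkin}, arXiv:1401.2479.

\bibitem[Ru]{Rubio} J. L. Rubio de Francia, {\em Factorization theory and $A_p$ weights}, Amer. J. Math. 106 (1984), 533--547.

\bibitem[Sa]{Sarkar} A. D. Sarkar, {\em Subadditivity of analytic capacity}, arXiv:2612.12389.

\bibitem[To1]{Tolsa-sem} X. Tolsa, {\em Painlev\'e's problem and the semiadditivity of analytic capacity}, Acta Math. 190 (2003), 105--149.

\bibitem[To2]{Tolsa-bilip} X. Tolsa, {\em Bilipschitz maps, analytic capacity, and the Cauchy integral}, Ann. of Math. 162 (2005), 1243--1304.

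\bibitem[To3]{Tolsa-cantor} X. Tolsa, {\em Calder\'on--Zygmund capacities and Wolff potentials on Cantor sets}, J. Geom. Anal. 21 (2011), 195--223.

\bibitem[To4]{Tolsa-book} X. Tolsa, {\em Analytic capacity, the Cauchy transform, and non-homogeneous Calder\'on--Zygmund theory}, Progress in Mathematics 307, Birkh\"auser, 2014.

\end{thebibliography}

\end{document}
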